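\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\eps}{\varepsilon}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\begin{abstract}
  Let $E$ be a countable Borel equivalence relation on a Polish space. We construct a Borel
  family of continuum many free products of $E$ with treeable relations, such that any countable
  Borel equivalence relation carrying a measure with spectral gap is reducible to only countably
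  many of them. It follows that a treeable relation containing the universal treeable relation need
  not be universal treeable, which settles the treeable form of a question of Hjorth. It also
  follows that there are continuum many pairwise incomparable weakly universal relations, and that
  every basis for the weakly universal relations has at least continuum many members. Both
  statements remain true among treeable relations.
\end{abstract}

\title{Incomparable enlargements of equivalence relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section*{Introduction}

An equivalence relation on a Polish space is \emph{countable Borel} if it is Borel as a set of
pairs and each of its classes is countable. Given such relations $E$ on $X$ and $F$ on $Y$, a Borel
map $\phi \colon X \to Y$ is a \emph{homomorphism} if $x \mathrel{E} x'$ implies $\phi(x)
\mathrel{F} \phi(x')$. A homomorphism is a \emph{reduction} if the converse implication also holds,
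and a \emph{weak reduction} if it is countable-to-one. For a Borel probability measure $\mu$ on
$X$, we call $E$ \emph{$\mu$-reducible} to $F$ if its restriction to some $\mu$-conull Borel set
has a reduction to $F$, and \emph{measure reducible} to $F$ if this happens for every $\mu$.
Background can be found in \cite{Kechris, KechrisCBER}.

A countable Borel equivalence relation is \emph{treeable} if its classes are the connected
components of an acyclic Borel graph. A member of a class of relations is \emph{universal} for the
class if all members have reductions to it, and \emph{weakly universal} if they all have weak
reductions to it. When no class is named, we mean the class of all countable Borel equivalence
relations. The orbit relation $E_\infty$ of the shift action of $\F_2$ on $2^{\F_2}$ is universal
\cite{DJK}, and its restriction $E_{\infty T}$ to the free part is universal treeable \cite{JKL}. A
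\emph{basis} for a class, under a given notion of reducibility, is a subclass that has a member
below each member of the class.

If $E \subseteq F$ are relations on the same uncountable space, then the identity is a weak
reduction of $E$ to $F$. When $E$ is hyperfinite there is also a reduction. Adams \cite{Adams}
found the first pair for which there is none. Hjorth \cite{HjorthTreeable} produced treeable pairs,
and Conley--Miller \cite{ConleyMiller, ConleyMillerFree} found them inside a large class of
treeable relations near the bottom of the reducibility hierarchy. In all of these examples, the
relations are chosen for their rigidity.

Hjorth asked whether a relation that contains a universal one must be universal (see
\cite{Thomas}). Martin's conjecture implies that the answer is negative \cite{DoughertyKechris},
and Thomas \cite{Thomas} deduced from the conjecture that there are uncountably many weakly
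universal relations up to bireducibility. Steifer \cite{Steifer} recently answered the question
outright, by showing that Turing equivalence is not universal. His proof is specific to Turing
equivalence, which is not treeable. As far as we know, it has remained open whether a treeable
relation containing $E_{\infty T}$ must be universal treeable, and whether there is a least weakly
universal relation. Here we answer both questions negatively.

For a graph $H$ and an equivalence relation $E$ on $X$, let $E \vee H$ be the equivalence relation
that they generate. Let $H/E$ be the multigraph on $X/E$ with one edge joining $[x]_E$ to $[y]_E$
for each edge $\{x,y\}$ of $H$. We call $H$ \emph{acyclic over $E$} if $H/E$ is a forest, so that
in particular it has no loops or parallel edges. A \emph{free enlargement} of $E$ is a relation $E
\vee H$, where $H$ is a locally countable Borel graph that is acyclic over $E$. Such a relation is
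the free product of $E$ with a treeable relation, and it is treeable whenever $E$ is.

A \emph{kernel} on $X$ is a Borel assignment $x \mapsto P_x$ of Borel probability measures on $X$.
It acts on functions by $Pf(x) = \int f \, dP_x$, and it is \emph{along $E$} if $P_x([x]_E) = 1$
for all $x$. It \emph{preserves} $\mu$ if $\int P_x \, d\mu(x) = \mu$, in which case $\rho_\mu(P)$
denotes its norm on the functions of mean zero in $L^2(\mu)$. A Borel probability measure $\mu$
\emph{has spectral gap for $E$} if it is continuous and is preserved by a kernel $P$ along $E$ with
$\rho_\mu(P) < 1$. We do not require $\mu$ to be $E$-quasi-invariant. By Kesten's theorem, the
simple random walk on $\F_2$ shows that the fair coin measure has spectral gap for both $E_\infty$
and $E_{\infty T}$.

\begin{theoremA}
  Suppose that $E$ is a countable Borel equivalence relation on a Polish space. Then there is a
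  Borel sequence $(F_r)_{r \in \R}$ of free enlargements of $E$ with the following property. If $R$
  is a countable Borel equivalence relation and $\mu$ has spectral gap for $R$, then $R$ is
  $\mu$-reducible to $F_r$ for only countably many $r$.
\end{theoremA}

\begin{theoremB}
  \leavevmode
  \begin{enumerate}
    \item There are continuum many treeable relations containing $E_{\infty T}$ that are pairwise
      incomparable under measure reducibility, and to none of which $E_{\infty T}$ is measure
      reducible.
    \item There are continuum many weakly universal relations that are pairwise incomparable under
      measure reducibility.
    \item Every basis under measure reducibility for the weakly universal relations, or for the
      weakly universal treeable relations, has at least continuum many members.
  \end{enumerate}
\end{theoremB}

The same statements for Borel reducibility follow at once. In fact, we obtain an antichain as in
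(1) above every relation that has a measure with spectral gap (Theorem \ref{thm:antichain}). We do
not know whether this holds above every relation that is not measure hyperfinite.

The difficulty is that the relations $F_r$ have no rigidity to exploit, and the image of a
reduction into one of them can be carried by any measure whatsoever. We therefore plant a
recognizable action of a free group on all measures with spectral gap at once.

In \S\ref{sec:measures}, we show that such measures can be approximately recovered from their
typical points by countably many Borel procedures. In \S\ref{sec:matchings}, we match two Borel
families of measures without creating cycles. In \S\ref{sec:copies}, we use these matchings to
plant the actions, and show that a fixed measured relation contains only countably many of them.
Theorems A and B are proved in \S\ref{sec:antichains}.

\section{Measures with spectral gap} \label{sec:measures}

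We write $\Prob(X)$ for the standard Borel space of Borel probability measures on $X$, and set
$\|\alpha - \beta\| = \sup_B |\alpha(B) - \beta(B)|$, where $B$ ranges over Borel sets. The
Lusin--Novikov theorem and the Borel dependence of integrals on parameters \cite[Theorems 18.10 and
17.25]{Kechris} will be used without comment.

We begin by noting that spectral gap passes upward through weak reductions.

\begin{proposition} \label{prop:push}
  Suppose that $E$ and $F$ are countable Borel equivalence relations, $\mu$ has spectral gap for
  $E$, and $\phi$ is a weak reduction to $F$ of the restriction of $E$ to a $\mu$-conull Borel set.
  Then $\nu = \phi_* \mu$ has spectral gap for $F$.
\end{proposition}

\begin{proof}
  The measure $\nu$ is continuous because the fibers of $\phi$ are countable. Let $P$ witness the
  spectral gap of $\mu$, and disintegrate $\mu = \int \mu_y \, d\nu(y)$ over $\phi$. For
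  $\nu$-almost every $y$, the formula $P'_y = \int \phi_* P_x \, d\mu_y(x)$ defines a probability
  measure on $[y]_F$. Put $P'_y = \delta_y$ on a null Borel set containing the remaining points.
  Then $P'$ preserves $\nu$, and $(P'f) \circ \phi$ is the conditional expectation of $P(f \circ
  \phi)$ given $\phi$. Hence $\rho_\nu(P') \le \rho_\mu(P)$.
\end{proof}

The next lemma finds a large set that the kernel seldom leaves, from any starting point. It is a
variant of the majority lemma of \cite[\S3]{Steifer}; see also \cite[Lemma 2.7]{Liu}.

\begin{lemma} \label{lem:core}
  Suppose that $0 < \eta \le 1$, $P$ is a kernel on $X$ preserving $\nu$ with $\rho_\nu(P) \le
  \eta/6$, and $B \subseteq X$ is a Borel set with $\nu(B) \le \eta/8$. Then there is a Borel set
  $C \subseteq X \setminus B$ such that $\nu(C) \ge 1 - \eta/4$ and $P_x(C) \ge 1 - \eta/2$ for all
  $x \in C$.
\end{lemma}

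\begin{proof}
  Define an increasing sequence of Borel sets by $B_0 = B$ and $B_{n+1} = B \cup \{x \mid P_x(B_n)
  > \eta/2\}$. If $\nu(B_n) \le \eta/4$, then Chebyshev's inequality gives
  \[
    \nu(\{x \mid P_x(B_n) > \eta/2\}) \le (4/\eta)^2 (\eta/6)^2 \nu(B_n) \le \eta/9,
  \]
  so $\nu(B_{n+1}) \le \eta/4$. Take $C = X \setminus \bigcup_n B_n$.
\end{proof}

For $0 < \eta < 1/2$ and a compactly supported $\alpha \in \Prob(\R)$ with quantile function
$q_\alpha$, the \emph{trimmed mean} of $\alpha$ is
\[
  M_\eta(\alpha) = \frac{1}{1 - 2\eta} \int_\eta^{1-\eta} q_\alpha(u) \, du.
\]
It commutes with translations and with the reflection $s \mapsto -s$, and it is monotone for the
stochastic order.

\begin{lemma} \label{lem:trim}
  Suppose that $\alpha \in \Prob(\R)$ is compactly supported and $\beta \le \alpha$ is a measure of
  total mass $1 - \eta$. Then
  \[
    (1 - 2\eta) |M_\eta(\alpha)| \le \Bigl| \int s \, d\beta(s) \Bigr| +
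      \Bigl( \eta \int s^2 \, d\beta(s) \Bigr)^{1/2}.
  \]
\end{lemma}

\begin{proof}
  By symmetry, it suffices to bound $M_\eta(\alpha)$ from above. If $b$ lies to the right of the
  support of $\alpha$, then $\alpha$ is stochastically dominated by $\alpha' = \beta + \eta
  \delta_b$. Trimming $\alpha'$ removes the atom at $b$ and a measure $\beta' \le \beta$ of mass
  $\eta$. So $(1 - 2\eta) M_\eta(\alpha) \le \int s \, d\beta - \int s \, d\beta'$, and the
  Cauchy--Schwarz inequality bounds the last integral.
\end{proof}

A \emph{smooth family} on $X$ consists of a standard Borel space $W$, a Borel function $p$ from a
Borel subset of $X$ to $W$, and a Borel sequence $(\lambda_w)_{w \in W}$ of continuous probability
measures such that $\lambda_w(p^{-1}(w)) = 1$ for all $w$. A kernel $T$ is \emph{$\eta$-accurate
for $\nu$} if there is a kernel $P$ preserving $\nu$ such that
\[
  \rho_\nu(P) \le \eta/6 \quad \text{and} \quad
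  \nu(\{x \mid \|T_x - P_x\| > \eta/2\}) \le \eta/8.
\]

A single kernel can be accurate for continuum many orthogonal measures. We next show that it
nevertheless determines each of them, up to a small error, from a typical point. Iterated trimmed
means are a standard device for reaching approximate agreement in the presence of faults
\cite{DLPSW}.

\begin{proposition} \label{prop:recover}
  Suppose that $X$ is an uncountable Polish space, $T$ is a kernel on $X$, and $0 < \eta \le
  10^{-3}$. Then there is a smooth family on $X$ that has a member within distance $45\sqrt{\eta}$
  of every continuous $\nu \in \Prob(X)$ for which $T$ is $\eta$-accurate.
\end{proposition}

\begin{proof}
  We can assume that $X = 2^\N$. Let $\mathscr{A}$ be the algebra of clopen sets. For Borel $f
  \colon X \to [0,1]$, put $Qf(x) = M_\eta(f_* T_x)$, and define $v \colon X \to
  [0,1]^{\mathscr{A}}$ by
  \[
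    v(x)(U) = \limsup_{n \to \infty} Q^n 1_U(x).
  \]
  The set of pairs $(u, \lambda) \in [0,1]^{\mathscr{A}} \times \Prob(X)$ such that $|\lambda(U) -
  u(U)| \le 11\sqrt{\eta}$ for all $U \in \mathscr{A}$ is compact. So there is a Borel function
  $\sigma \colon [0,1]^{\mathscr{A}} \to \Prob(X)$ that picks such a $\lambda$ whenever one exists
  \cite[Theorem 18.18]{Kechris}. Set $\pi = \sigma \circ v$ and
  \[
    A_\lambda = \{x \mid \pi(x) = \lambda \text{ and } \lambda(\{x\}) = 0\}.
  \]
  The smooth family has index set $W = \{\lambda \mid \lambda(A_\lambda) > 0\}$ and function $\pi
  \rest \pi^{-1}(W)$. Its member with index $\lambda$ is $\lambda$ conditioned on $A_\lambda$.

  Suppose now that $\nu$ is continuous and $P$ witnesses that $T$ is $\eta$-accurate for $\nu$.
  Apply Lemma \ref{lem:core} to $B = \{x \mid \|T_x - P_x\| > \eta/2\}$ to obtain $C$. For each $x
  \in C$, there is a measure $\beta_x$ of mass $1 - \eta$ lying below both $T_x$ and $P_x \rest C$.

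  Given a Borel function $f \colon X \to [0,1]$, let $c$ be its $\nu$-average over $C$ and set $g =
  (f - c) 1_C$. For $x \in C$, Lemma \ref{lem:trim} and the fact that $P_x - \beta_x$ has mass
  $\eta$ give
  \begin{align*}
    (1 - 2\eta) |Qf(x) - c|
      & \le \Bigl| \int g \, d\beta_x \Bigr| + \Bigl( \eta \int g^2 \, d\beta_x \Bigr)^{1/2} \\
      & \le |Pg(x)| + 2 \bigl( \eta P(g^2)(x) \bigr)^{1/2}.
  \end{align*}
  As $g$ has mean zero and $P$ preserves $\nu$, taking norms in $L^2(\nu)$ yields
  \begin{equation} \label{eq:contract}
    \|(Qf - c) 1_C\|_2 \le (\eta/3 + 4\sqrt{\eta}) \|g\|_2 \le \kappa \|(f - c) 1_C\|_2,
  \end{equation}
  where $\kappa = 5\sqrt{\eta} \le 1/2$.

  Fix $U \in \mathscr{A}$. Let $c_n$ be the average of $Q^n 1_U$ over $C$, and put $a_n = \|(Q^n
  1_U - c_n) 1_C\|_2$. Then $a_0 \le 1/2$, and \eqref{eq:contract} says that
  \[
    a_{n+1}^2 + \nu(C) (c_{n+1} - c_n)^2 \le \kappa^2 a_n^2.
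  \]
  Hence $a_n \le \kappa^n / 2$ and $|c_{n+1} - c_n| \le \kappa^{n+1}$. So $c_n$ converges to a
  number $u(U)$, and $Q^n 1_U$ converges to $u(U)$ almost everywhere on $C$. Moreover,
  \[
    |u(U) - \nu(U)| \le 2\kappa + |c_0 - \nu(U)| \le 10\sqrt{\eta} + \eta/4 \le 11\sqrt{\eta}.
  \]

  Put $\lambda = \sigma(u)$. Then $|\lambda(U) - \nu(U)| \le 22\sqrt{\eta}$ for all clopen $U$, so
  $\|\lambda - \nu\| \le 22\sqrt{\eta}$. Almost every $x \in C$ satisfies $v(x) = u$, and the atoms
  of $\lambda$ form a $\nu$-null set. Thus $\nu(A_\lambda) \ge 1 - \eta/4$, so $\lambda(A_\lambda)
  \ge 1 - 23\sqrt{\eta} > 0$. It follows that $\lambda \in W$, and that conditioning on $A_\lambda$
  moves $\lambda$ by at most $23\sqrt{\eta}$.
\end{proof}

It remains to see that countably many kernels suffice. Suppose that $E$ is a countable Borel
equivalence relation on $X$. Fix a countable algebra generating the Borel sets, and Borel functions
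$f_n \colon X \to X$ whose graphs have union $E$. Let $\mathscr{T}(E)$ be the countable set of
kernels $x \mapsto \sum_n q_n(x) \delta_{f_n(x)}$, where $(q_n(x))_{n \in \N}$ is a finitely
supported rational probability vector that is constant on each piece of a finite partition of $X$
into sets from the algebra.

\begin{proposition} \label{prop:kernels}
  Suppose that $(E_k)_{k \in \N}$ is an increasing sequence of countable Borel equivalence
  relations on a Polish space, $\nu$ has spectral gap for $\bigcup_k E_k$, and $0 < \eta \le 1$.
  Then some kernel in $\bigcup_k \mathscr{T}(E_k)$ is $\eta$-accurate for $\nu$.
\end{proposition}

\begin{proof}
  Passing to a power, we obtain a kernel $P$ along $\bigcup_k E_k$ that preserves $\nu$ and has
  $\rho_\nu(P) \le \eta/6$. Fix $k$ such that $P_x([x]_{E_k}) > 1 - \eta/2$ outside a set of
  measure at most $\eta/16$, and let $(f_n)$ be the functions chosen for $E_k$. For each $x$
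  outside this set, there is a finitely supported rational probability vector $q$ with $\|\sum_n
  q_n \delta_{f_n(x)} - P_x\| \le \eta/2$. Choosing the first such vector in some enumeration gives
  a Borel function with countably many values. Outside a further set of measure at most $\eta/16$,
  it agrees with one that is constant on the pieces of a finite partition from the algebra.
\end{proof}

\section{Acyclic matchings} \label{sec:matchings}

We first record a closure property. If $H$ is acyclic over $E$ and $H'$ is acyclic over $E \vee H$,
then $H \cup H'$ is acyclic over $E$, because contracting the forest $H/E$ inside $(H \cup H')/E$
leaves $H'/(E \vee H)$. In particular, free enlargements of treeable relations are treeable.
Acyclicity over $E$ also passes to increasing unions.

For a single measure, a generic measure-preserving transformation puts two countable groups of such
transformations in free position \cite{Tornquist}. We need a version that works for all measures in
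a smooth family at once. Here a cycle may pass through the fibers of many different measures, so it
is not enough to treat each fiber separately.

\begin{proposition} \label{prop:matching}
  Suppose that $X_0$ and $X_1$ are disjoint standard Borel spaces, $E$ is a countable Borel
  equivalence relation on $X_0 \cup X_1$, $(\lambda^j_w)_{w \in W}$ is a smooth family on $X_j$
  with function $p_j$ for $j < 2$, and $\eps > 0$. Then there are a Borel set $D \subseteq
  \dom(p_0)$ and a Borel injection $\theta \colon D \to \dom(p_1)$ such that:
  \begin{enumerate}
    \item $p_1 \circ \theta = p_0 \rest D$.
    \item $\lambda^0_w(D) \ge 1 - \eps$ and $\theta_*(\lambda^0_w \rest D) \le \lambda^1_w$ for all
      $w \in W$.
    \item The graph with edges $\{x, \theta(x)\}$, for $x \in D$, is acyclic over $E$.
  \end{enumerate}
\end{proposition}

\begin{proof}
  Put $X = X_0 \cup X_1$. We will label the points of $X$ by sequences of natural numbers, and
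  match points that have the same label.

  \begin{lemma} \label{lem:split}
    Suppose that $j < 2$, $c$ is a Borel function from $X_j$ to a countable set, and $(w,a) \mapsto
    q_{w,a} \in \Prob(\N)$ is Borel. Then there is a Borel function $d \colon X_j \to \N$ such that
    $\lambda^j_w(c = a, \, d = b) = q_{w,a}(b) \, \lambda^j_w(c = a)$ for all $w$, $a$, and $b$.
  \end{lemma}

  \begin{proof}
    Identify $X_j$ with a Borel subset of $\R$. For $x$ with $p_j(x) = w$, $c(x) = a$, and
    $\lambda^j_w(c = a) > 0$, let $u(x)$ be the conditional $\lambda^j_w$-probability of $(-\infty,
    x]$ given $c = a$. As $\lambda^j_w$ is continuous, $u$ is uniformly distributed on $[0,1]$
    given $c = a$. Let $d(x)$ be the least $b$ with $u(x) \le \sum_{b' \le b} q_{w,a}(b')$, and put
    $d(x) = 0$ where this is undefined.
  \end{proof}

  Call a Borel function $\ell$ from $X$ to a countable set \emph{balanced} if it has the same
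  distribution under $\lambda^0_w$ as under $\lambda^1_w$, for every $w$. A \emph{refinement} of
  $\ell$ is a balanced function of the form $(\ell, d)$, where $d$ is Borel with countable range.
  We identify a refinement of a refinement with a refinement. Two points are
  \emph{$\ell$-partners} if one lies in $X_0$, the other lies in $X_1$, and $\ell$ agrees on them.

  \begin{lemma} \label{lem:refine}
    Suppose that $\ell$ is balanced, $A$ is a union of level sets of $\ell$, and $g \colon X \to
    \N$ is Borel. Then there is a refinement $\ell'$ of $\ell$, with the same level sets as $\ell$
    within $A$, such that $g \rest (X_j \setminus A)$ is a function of $\ell'$ for each $j < 2$.
  \end{lemma}

  \begin{proof}
    Let $d$ be $0$ on $A$ and agree with $g$ on $X_0 \setminus A$. Define $d$ on $X_1 \setminus A$
    by Lemma \ref{lem:split}, with $c = \ell$ and with $q_{w,a}$ the conditional distribution of
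    $d$ under $\lambda^0_w$ given $\ell = a$ (or $\delta_0$ if this event is null). Then $(\ell,
    d)$ is balanced. Now repeat, starting from $(\ell, d)$ and exchanging the roles of $X_0$ and
    $X_1$.
  \end{proof}

  The next lemma rules out cycles of a given shape that have exactly one edge in $A$.

  \begin{lemma} \label{lem:word}
    Suppose that $\ell$ is balanced, $A$ is a union of level sets of $\ell$, $f_0, \ldots, f_k
    \colon X \to X$ are Borel, and $\delta > 0$. Then there are a refinement $\ell'$ of $\ell$ and
    a Borel set $N \subseteq X_0$, with $\lambda^0_w(N) \le \delta$ for all $w$, such that the
    following holds. If $v_0 \in X_0 \cap A$ and $u_{k+1} \in X_1 \cap A$ are $\ell'$-partners,
    $u_i, v_i \notin A$ are $\ell'$-partners for $1 \le i \le k$, and $f_i(v_i) = u_{i+1}$ for $0
    \le i \le k$, then $v_0 \in N$.
  \end{lemma}

  \begin{proof}
    Fix an integer $M \ge 1/\delta$. By Lemma \ref{lem:split}, there is a Borel function $g_{k+1}
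    \colon X \to \{0, \ldots, M-1\}$ that is uniformly distributed given $\ell$ under each
    $\lambda^1_w$. Put $\ell_{k+1} = \ell$. For $i = k, \ldots, 1$ in turn, apply Lemma
    \ref{lem:refine} to $\ell_{i+1}$, $A$, and $g_{i+1} \circ f_i$ to obtain $\ell_i$. There is
    then a Borel function $g_i \colon X \to \N$ such that
    \[
      g_i(u) = g_{i+1}(f_i(v)) \quad \text{whenever $u, v \notin A$ are $\ell_i$-partners,}
    \]
    since the right side depends only on $\ell_i(u)$ and on which $X_j$ contains $u$. Set $g_0 =
    g_1 \circ f_0$.

    By Lemma \ref{lem:split} again, there is a Borel function $e \colon X_0 \to \{0, \ldots, M-1\}$
    that is uniformly distributed given $(\ell, g_0)$ under each $\lambda^0_w$. Let $e'$ agree with
    $e$ on $X_0 \cap A$, agree with $g_{k+1}$ on $X_1 \cap A$, and vanish off $A$. As $\ell_1$ and
    $\ell$ have the same level sets within $A$, the function $\ell' = (\ell_1, e')$ is balanced.
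    The set $N = \{x \in X_0 \mid e(x) = g_0(x)\}$ has measure at most $1/M$ under each
    $\lambda^0_w$. For points as in the statement,
    \[
      g_0(v_0) = g_1(u_1) = \cdots = g_{k+1}(u_{k+1}) = e(v_0),
    \]
    so $v_0 \in N$.
  \end{proof}

  Fix a countable set of Borel functions $X \to X$ whose graphs have union $E$, and Borel sets
  $U_n$ separating the points of $X$. A \emph{task} is a pair consisting of a sequence $s \in
  \N^{<\N}$ and a non-empty finite sequence of functions from this set. List all tasks, with
  repetitions allowed, so that the first entry of the $n$th task has length at most $n$.

  We recursively construct balanced functions $\ell_n \colon X \to \N^n$, each obtained from the
  previous one by adding a coordinate. Suppose that the $n$th task is $(s, (f_0, \ldots, f_k))$.
  Apply Lemma \ref{lem:word} to $\ell_n$, the set $A$ of points $x$ for which $\ell_n(x)$ extends
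  $s$, these functions, and $\delta = \eps 2^{-n-1}$. Call the resulting set $N_n$. Then refine
  further by Lemma \ref{lem:refine}, with $A = \emptyset$ and $g = 1_{U_n}$. Coding the added data
  by a single natural number gives $\ell_{n+1}$.

  The limit $\ell \colon X \to \N^\N$ is Borel and is injective on each $X_j$. Hence $\theta =
  (p_1, \ell)^{-1} \circ (p_0, \ell)$ is a Borel injection on a Borel set $D_0 \subseteq X_0$. For
  each $w$, the measures $\ell_* \lambda^0_w$ and $\ell_* \lambda^1_w$ agree on basic open sets,
  and are therefore equal. So $\lambda^0_w(D_0) = 1$ and $\theta_* \lambda^0_w = \lambda^1_w$.
  Restrict $\theta$ to $D = D_0 \setminus \bigcup_n N_n$. Conditions (1) and (2) then hold.

  Suppose that (3) fails. Then there are $k \ge 0$ and distinct edges $\{v_0, u_{k+1}\}$ and
  $\{u_i, v_i\}$, for $1 \le i \le k$, such that $v_i \mathrel{E} u_{i+1}$ for $0 \le i \le k$.
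  Reversing the cycle if necessary, we can assume that $v_0 \in D$. Choose functions $f_i$ from our
  countable set with $f_i(v_i) = u_{i+1}$. Distinct edges have distinct labels, so some initial
  segment $s$ of $\ell(v_0)$ is not an initial segment of $\ell(u_i)$ for any $1 \le i \le k$. If
  $(s, (f_0, \ldots, f_k))$ is the $n$th task, then $v_0 \in N_n$, contradicting the fact that $v_0
  \in D$.
\end{proof}

\section{Approximate copies of free actions} \label{sec:copies}

We now describe the actions to be planted. Let $K = \mathrm{SL}_3(\Z_2)$, where $\Z_2$ is the ring
of $2$-adic integers, and let $k_1, \ldots, k_d$ generate its dense subgroup $\mathrm{SL}_3(\Z)$.
Let $\Gamma$ be the free group on $\gamma_0, \ldots, \gamma_d$, and let $B$ be the free part of the
shift action of $\Gamma$ on $2^\Gamma$. Equip $\Omega = B \times K$ with the product $m$ of the
fair coin measure and Haar measure. For each $t \in K$, define a free $m$-preserving action
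$\cdot_t$ of $\Gamma$ on $\Omega$ by
\[
  \gamma_0 \cdot_t (b, k) = (\gamma_0 \cdot b, \, tk), \qquad
  \gamma_i \cdot_t (b, k) = (\gamma_i \cdot b, \, k_i k) \quad (1 \le i \le d).
\]

The action of $\Lambda = \langle \gamma_1, \ldots, \gamma_d \rangle$ does not depend on $t$. Its
representation on the functions of mean zero is the sum of $L^2_0(K)$ and $L^2_0(B) \otimes
L^2(K)$. The first summand has no almost invariant vectors, because $\mathrm{SL}_3(\Z)$ is dense in
$K$ and has property (T). Neither does the second, because it is a multiple of the regular
representation of the non-amenable group $\Lambda$ (see \cite{BHV} for these facts). So there is a
constant $c > 0$ such that
\begin{equation} \label{eq:gap}
  m(A) (1 - m(A)) \le c \max_{1 \le i \le d} m(A \mathbin{\triangle} \gamma_i^{-1} A)
\end{equation}
for all Borel sets $A \subseteq \Omega$. Put $\eps_0 = \min(1/10, \, 1/(60c))$.

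Suppose that $R$ is a countable Borel equivalence relation on $Y$ and $\mu \in \Prob(Y)$. An
\emph{$\eps$-copy of $\cdot_t$ in $(R, \mu)$} is a Borel injection $\psi \colon D \to Y$, on a
Borel set $D \subseteq \Omega$, such that $\|\psi_*(m \rest D) - \mu\| \le \eps$ and such that
$\psi(z) \mathrel{R} \psi(\gamma_i \cdot_t z)$ whenever $i \le d$ and both sides are defined. Note
that $m(D) \ge 1 - \eps$.

The following is a separability argument of the kind used in \cite{HjorthDye}.

\begin{proposition} \label{prop:countable}
  Suppose that $Y$ is a Polish space, $R$ is a countable Borel equivalence relation on $Y$, and
  $\mu \in \Prob(Y)$. Then there are only countably many $t \in K$ for which there is an
  $\eps_0$-copy of $\cdot_t$ in $(R, \mu)$.
\end{proposition}

\begin{proof}
  Write $\eps = \eps_0$, and suppose that there are $\eps$-copies $\psi_t \colon D_t \to Y$ for
  uncountably many $t$. For $i \le d$, put $D_{t,i} = \{z \in D_t \mid \gamma_i \cdot_t z \in
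  D_t\}$. Then $m(D_t \setminus D_{t,i}) \le \eps$, so $\mu(\psi_t(D_{t,i})) \ge 1 - 3\eps$. Define
  $g_{t,i} \colon Y \to Y$ by $g_{t,i}(\psi_t(z)) = \psi_t(\gamma_i \cdot_t z)$ for $z \in
  D_{t,i}$, and as the identity elsewhere.

  The Borel functions with graphs contained in $R$ form a separable space under the pseudo-metric
  $\mu(\{y \mid g(y) \ne g'(y)\})$. Indeed, each such function is described by a countable Borel
  partition of $Y$, and the measure algebra of $\mu$ is separable. So there are $s \ne t$ such
  that, for all $i \le d$, the functions $g_{s,i}$ and $g_{t,i}$ agree outside a set of measure at
  most $\eps$. Put
  \[
    Y_i = \{y \in \psi_t(D_{t,i}) \mid g_{s,i}(y) = g_{t,i}(y)\}, \qquad
    \Omega_i = D_{s,i} \cap \psi_s^{-1}(Y_i).
  \]
  Then $\mu(Y_i) \ge 1 - 4\eps$ and $m(\Omega_i) \ge 1 - 6\eps$. For $z \in \Omega_i$, the partial
  function $\sigma = \psi_t^{-1} \circ \psi_s$ is defined at $z$ and at $\gamma_i \cdot_s z$, and
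  \begin{equation} \label{eq:equivariant}
    \sigma(\gamma_i \cdot_s z) = \gamma_i \cdot_t \sigma(z).
  \end{equation}

  Let $\chi \colon \Omega \to K$ be the projection. Define $h(z) = \chi(z)^{-1} \chi(\sigma(z))$ on
  the domain of $\sigma$, and $h(z) = 1$ elsewhere. By \eqref{eq:equivariant}, $h(\gamma_i \cdot_s
  z) = h(z)$ whenever $1 \le i \le d$ and $z \in \Omega_i$. So \eqref{eq:gap} gives $m(A)(1 - m(A))
  \le 6c\eps \le 1/10$ for every set $A = h^{-1}(U)$ with $U \subseteq K$ Borel. Each such set
  therefore has measure at most $1/8$ or at least $7/8$. Hence every finite Borel partition of $K$
  has a piece of $h_* m$-measure at least $7/8$. Refining the partitions so as to separate points,
  we find $a \in K$ with $m(h^{-1}(a)) \ge 7/8$.

  As $6\eps + 1/4 < 1$, there exists $z \in \Omega_0$ with $h(z) = h(\gamma_0 \cdot_s z) = a$. By
  \eqref{eq:equivariant}, this says that
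  \[
    \chi(z)^{-1} \chi(\sigma(z)) = \chi(z)^{-1} s^{-1} t \, \chi(\sigma(z)).
  \]
  Thus $s = t$, a contradiction.
\end{proof}

We next plant prescribed actions on all members of a smooth family.

\begin{proposition} \label{prop:plant}
  Suppose that $X$ is a Polish space, $E$ is a countable Borel equivalence relation on $X$,
  $(\lambda_w)_{w \in W}$ is a smooth family on $X$ with function $p$, $t \colon W \to K$ is Borel,
  and $\eps > 0$. Then there is a locally finite Borel graph $H$ on $X$, acyclic over $E$, such
  that each edge of $H$ lies in a fiber of $p$, and for every $w \in W$ there is an $\eps$-copy of
  $\cdot_{t(w)}$ in $(E \vee H, \lambda_w)$.
\end{proposition}

\begin{proof}
  Put $X_0 = W \times \Omega$, with the smooth family $(\delta_w \times m)_{w \in W}$. Let $G$ be
  the graph on $X_0$ that joins $(w,z)$ to $(w, \gamma_i \cdot_{t(w)} z)$ for $i \le d$. It is
  acyclic because the actions are free. Let $E'$ be the relation on the disjoint union of $X_0$ and
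  $X$ that is equality on $X_0$ and $E$ on $X$. Apply Proposition \ref{prop:matching} to $E' \vee
  G$ and the two families, obtaining $\theta \colon D \to X$. Let $H$ be the image under $\theta$
  of the restriction of $G$ to $D$.

  The union of $G$ and the edges $\{u, \theta(u)\}$ is acyclic over $E'$. Contracting the latter
  edges in the resulting forest identifies each $u \in D$ with $[\theta(u)]_E$, and identifies no
  two $E$-classes. The outcome is a forest containing $H/E$, so $H$ is acyclic over $E$. Condition
  (1) of Proposition \ref{prop:matching} puts each edge of $H$ in a fiber of $p$. Condition (2)
  shows that $z \mapsto \theta(w,z)$ is the required copy.
\end{proof}

\section{Antichains and bases} \label{sec:antichains}

We now combine the three previous sections. Adding edges creates new measures with spectral gap, so
the planting has to be repeated infinitely often.

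\begin{proposition} \label{prop:main}
  Suppose that $X$ is a Polish space, $E$ is a countable Borel equivalence relation on $X$, and $0
  < \eps < 1$. Then there is a Borel sequence $(F_t)_{t \in K}$ of free enlargements of $E$ with
  the following property. If $R$ is a countable Borel equivalence relation, $\mu$ has spectral gap
  for $R$, and $R$ is $\mu$-reducible to $F_t$, then there is an $\eps$-copy of $\cdot_t$ in $(R,
  \mu)$.
\end{proposition}

\begin{proof}
  We can assume that $X$ is non-empty. Fix $0 < \eta \le 10^{-3}$ with $45\sqrt{\eta} \le \eps/3$.
  Put $X^* = K \times X \times \N$, let $\tau \colon X^* \to K$ be the projection, and let $E_0$
  relate $(t,x,i)$ to $(t',x',i')$ when $t = t'$ and $x \mathrel{E} x'$. We recursively construct
  locally finite Borel graphs $H_n$ on $X^*$ whose edges lie in fibers of $\tau$, such that $H_n$
  is acyclic over $E_n$, and we put $E_{n+1} = E_n \vee H_n$. At stage $n$ we treat one kernel $T
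  \in \bigcup_{k \le n} \mathscr{T}(E_k)$, dovetailing so that every kernel in $\bigcup_k
  \mathscr{T}(E_k)$ is treated at some stage.

  To treat $T$, take the smooth family $(\lambda_w)_{w \in W}$, with function $p$, that Proposition
  \ref{prop:recover} provides for $T$ and $\eta$. Let $W'$ be the Borel set of those $w$ for which
  some fiber $\tau^{-1}(t)$ has $\lambda_w$-measure greater than $1/2$. Write $t(w)$ for this $t$,
  and $\lambda'_w$ for $\lambda_w$ conditioned on this fiber. Then $(\lambda'_w)_{w \in W'}$ is a
  smooth family, whose function is the restriction of $p$ to
  \[
    \{x \in p^{-1}(W') \mid \tau(x) = t(p(x))\}.
  \]
  Let $H_n$ be the graph obtained by applying Proposition \ref{prop:plant} to $E_n$, this family,
  the function $w \mapsto t(w)$, and $\eps/3$.

  The graph $H^* = \bigcup_n H_n$ is acyclic over $E_0$, and $F^* = \bigcup_n E_n$ equals $E_0 \vee
  H^*$. Define
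  \[
    x \mathrel{F_t} x' \iff (t,x,0) \mathrel{F^*} (t,x',0).
  \]
  Let $H^t$ be the projection to $X$ of the part of $H^*$ in $\tau^{-1}(t)$. No edge projects to a
  loop and no two edges have the same projection, so $H^t/E$ is isomorphic to a subforest of
  $H^*/E_0$. Thus $F_t = E \vee H^t$ is a free enlargement of $E$.

  Suppose now that $\mu$ has spectral gap for $R$, the set $C$ is $\mu$-conull and Borel, and $\phi
  \colon C \to X$ reduces $R \rest C$ to $F_t$. As $\phi$ is countable-to-one, there is a Borel
  function $j \colon C \to \N$ such that $\phi^*(y) = (t, \phi(y), j(y))$ is injective. Then
  $\phi^*$ reduces $R \rest C$ to $F^*$, and $\nu = \phi^*_* \mu$ has spectral gap for $F^*$ by
  Proposition \ref{prop:push}. By Proposition \ref{prop:kernels}, the kernel treated at some stage
  $n$ is $\eta$-accurate for $\nu$. The smooth family of that stage therefore has a member with
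  $\|\lambda_w - \nu\| \le \eps/3$. As $\nu$ concentrates on $\tau^{-1}(t)$, it follows that $w \in
  W'$, $t(w) = t$, and $\|\lambda'_w - \lambda_w\| \le \eps/3$.

  The $(\eps/3)$-copy of $\cdot_t$ in $(E_{n+1}, \lambda'_w)$ planted at stage $n$ is thus an
  $\eps$-copy $\psi$ of $\cdot_t$ in $(F^*, \nu)$. It remains one when restricted to
  $\psi^{-1}(\phi^*(C))$, since $\nu$ concentrates on $\phi^*(C)$. As $\phi^*$ is an injective
  reduction, $(\phi^*)^{-1} \circ \psi$ is an $\eps$-copy of $\cdot_t$ in $(R, \mu)$.
\end{proof}

\begin{proof}[Proof of Theorem A]
  Apply Proposition \ref{prop:main} with $\eps = \eps_0$, appeal to Proposition
  \ref{prop:countable}, and reindex by a Borel bijection of $\R$ with $K$.
\end{proof}

The passage from countable sections to a perfect antichain in the next proof follows
\cite[\S3]{ConleyMillerFree}, where it is traced back to \cite{HjorthTreeable}.

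\begin{theorem} \label{thm:antichain}
  Suppose that $X$ is a Polish space, $E$ is a countable Borel equivalence relation on $X$, and
  $\mu$ has spectral gap for $E$. Then there is a Borel sequence $(F_r)_{r \in \R}$ of free
  enlargements of $E$ that are pairwise incomparable under $\mu$-reducibility, and to none of which
  $E$ is $\mu$-reducible.
\end{theorem}

\begin{proof}
  Take $(F_t)_{t \in K}$ from Proposition \ref{prop:main} with $\eps = \eps_0/2$. Let $S$ be the
  set of pairs $(s,t) \in K \times K$ for which there is an injection $\psi$, whose graph is a
  compact subset of $\Omega \times X$, such that:
  \begin{enumerate}
    \item $\|\psi_*(m \rest \dom(\psi)) - \mu\| \le \eps_0$.
    \item For $m$-almost all $z$ and all $i \le d$, we have $\psi(z) \mathrel{F_s} \psi(\gamma_i
      \cdot_t z)$ if both sides are defined.
  \end{enumerate}
  The space $\Omega$ is Polish, and the graphs of injections form a Borel set of compact subsets of
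  $\Omega \times X$. Condition (1) can be checked on a countable algebra, so both conditions are
  Borel in $(s,t,\psi)$. Hence $S$ is analytic, and so has the Baire property.

  After a null set is deleted from its domain, such a $\psi$ is an $\eps_0$-copy of $\cdot_t$ in
  $(F_s, \mu)$. So Proposition \ref{prop:countable} shows that for each $s$, there are only
  countably many $t$ with $(s,t) \in S$. The Kuratowski--Ulam theorem then shows that $S$ is
  meager, and Mycielski's theorem gives a Cantor set $L \subseteq K$ containing no distinct $s$ and
  $t$ with $(s,t) \in S$ \cite[Theorems 8.41 and 19.1]{Kechris}.

  Since $E \subseteq F_s$, the measure $\mu$ has spectral gap for $F_s$. If $F_s$ is
  $\mu$-reducible to $F_t$, there is therefore an $(\eps_0/2)$-copy of $\cdot_t$ in $(F_s, \mu)$.
  By Lusin's theorem, it is continuous on a compact set that omits measure at most $\eps_0/2$ from
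  its domain, so $(s,t) \in S$. Thus the relations $F_t$, for $t \in L$, are pairwise incomparable
  under $\mu$-reducibility. By Propositions \ref{prop:main} and \ref{prop:countable}, $E$ is
  $\mu$-reducible to only countably many of them. Discard those, and reindex the rest by $\R$.
\end{proof}

\begin{remark}
  The spectral gap characterization of strong ergodicity in \cite{HMV} provides a measure with
  spectral gap for every relation that has a continuous strongly ergodic quasi-invariant measure.
  Theorem \ref{thm:antichain} therefore applies to all such relations. We do not need this fact
  below.
\end{remark}

\begin{proof}[Proof of Theorem B]
  For (1) and (2), apply Theorem \ref{thm:antichain} to $E_{\infty T}$ and to $E_\infty$, with the
  fair coin measure. Free enlargements of $E_{\infty T}$ are treeable, and those of $E_\infty$ are
  weakly universal.

  For (3), let $E$ be $E_\infty$ or $E_{\infty T}$ according to the class under consideration, and
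  take $(F_r)_{r \in \R}$ from Theorem A. Every $F_r$ belongs to the class. Every member $R$ of the
  class receives a weak reduction from $E_{\infty T}$, so Proposition \ref{prop:push} gives a
  measure with spectral gap for $R$. Hence $R$ is measure reducible to $F_r$ for only countably
  many $r$. As $\R$ is not the union of fewer than continuum many countable sets, no family of
  fewer than continuum many members of the class is a basis.
\end{proof}

\end{document}
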